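\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\alt}{\mathrm{Alt}}
\newcommand{\symm}{\mathrm{Sym}}
\newcommand{\ch}{\mathrm{ch}\,}
\newcommand{\cE}{\mathcal{E}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Modular dimensions and maximal subgroups]{Dimensions of modular representations and the number of irreducible maximal subgroups of finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an almost simple classical group of dimension $n$ over a field of size $n^{o(1)}$ has only $n^{o(1)}$ conjugacy classes of irreducible maximal subgroups. Over a fixed field the bound is $2^{(1+o(1))\log n/\log\log n}$, which is best possible. The main tool is a lower bound for the dimension of a restricted irreducible module of a simple algebraic group, valid in all ranks and characteristics. It implies that this dimension is at least a power of the one given by Weyl's formula, with an exponent depending only on the characteristic. We also show that in every characteristic the representation growth of a group of Lie type has exponent $2/h$, where $h$ is the Coxeter number.
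\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite almost simple group whose socle $G_0$ is a classical group of dimension $n$ over $\F_q$, and let $m(G)$ be the number of conjugacy classes of maximal subgroups of $G$ that do not contain $G_0$. By Aschbacher's theorem \cite{As}, estimating $m(G)$ comes down to counting irreducible modular representations of quasisimple groups. In \cite{GLT}, R.~Guralnick, M.~Larsen and P.~H.~Tiep show that a simple algebraic group has at most $n^{3.8}$ restricted irreducible representations of dimension at most $n$, and deduce that $m(G)=O(n^6+n\log\log q)$. By counting cross-characteristic representations, J.~H\"as\"a \cite{Ha} obtains
\[
m(G)<2n^{5.2}+n\log_2\log_2 q.
\]

The subspace stabilisers, which form Aschbacher's family $\mathcal{C}_1$, are completely known and give $O(n)$ classes. We call the other maximal subgroups \emph{irreducible}, and write $m^*(G)$ for the number of their classes. For symmetric groups, the corresponding number was bounded by Liebeck, Martin and Shalev \cite{LMS}: $\symm(n)$ has $n^{o(1)}$ classes of primitive maximal subgroups. We prove the analogue for classical groups.

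\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, as $n\to\infty$, uniformly in $G$ and $q$,
\[
m^*(G)\le 2^{(1+o(1))\log n/\log\log n}\exp\bigl(C\sqrt{\log n\log q}\bigr).
\]
In particular, $m^*(G)=n^{o(1)}$ whenever $q=n^{o(1)}$.
\end{thm}

For example, $m(\PSL_n(q))=n-1+n^{o(1)}$ in this range. The theorem is sharp in two ways. For every fixed $q$,
\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\frac{\log m^*(\PSL_n(q))}{\log n/\log\log n}=\log 2,
\end{equation}
and the condition $q=n^{o(1)}$ cannot be relaxed to $q\le n^\delta$ for any $\delta>0$. For fields that are large compared with $n$, the theorem does not improve on the polynomial bounds. It follows from a count in which maximality plays no part.

\begin{thm}\label{thm:quasisimple}
The bound in Theorem \ref{thm:main} also holds for the number of conjugacy classes of absolutely irreducible quasisimple subgroups of $\GL_n(q)$.
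\end{thm}

The main obstacle is that the dimensions of irreducible modules in the defining characteristic are not known. Let $\bH$ be a simple, simply connected algebraic group of rank $r$ in characteristic $p>0$. Write $L(\lambda)$ and $V(\lambda)$ for the irreducible module and the Weyl module of highest weight $\lambda=\sum a_k\omega_k$, in Bourbaki's numbering. The weight is \emph{restricted} if all $a_k<p$. Put $k^*=\min(k,r+1-k)$ in type $A$, and $k^*=k$ in the other types.

\begin{thm}\label{thm:dimension}
There is an absolute constant $c>0$ such that for all $\bH$ and all restricted weights $\lambda$,
\[
\dim L(\lambda)\ge\prod_{k=1}^r\binom{r+k^*a_k}{r}^{c}.
\]
\end{thm}

\begin{cor}\label{cor:weyl}
There is an absolute constant $c>0$ such that for all $\bH$ and all restricted weights $\lambda$,
\[
\bigl(\dim V(\lambda)\bigr)^{c\log p/p}\le\dim L(\lambda)\le\dim V(\lambda).
\]
For every $p$, the exponent is best possible up to the value of $c$.
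\end{cor}

The lower bounds in \cite{GLT} come from counting distinct weights. That method cannot give Theorem \ref{thm:dimension}. For $p=2$, a restricted module has at most $\exp(O(r\log r))$ distinct weights, while our bound has order $r^2$ in the exponent for most $\lambda$.

The next theorem concerns representation growth. Let $R_n(\bH)$ be the number of restricted irreducible modules of dimension at most $n$. For a quasisimple group $H=\bH^F$ of Lie type and a prime $\ell\ne p$, let $R_n(H,\ell)$ be the number of irreducible $\ell$-modular representations of dimension at most $n$. Let $h$ be the Coxeter number of $\bH$.

\begin{thm}\label{thm:growth}
Let $R_n$ denote either $R_n(\bH)$ or $R_n(H,\ell)$.
\begin{enumerate}
\item[(a)] We have $R_n\le n^{C/r}\exp(C\sqrt{\log n})$ for an absolute constant $C$.
\item[(b)] For each $\epsilon>0$ we have $R_n\le C_\epsilon\, n^{2/h+\epsilon}$, where $C_\epsilon$ depends only on $\epsilon$.
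\item[(c)] The ratio $R_n(\bH)/\min(p^r,n^{2/h})$ lies between two positive constants that depend only on the root system.
\end{enumerate}
\end{thm}

For complex representations, the exponent $2/h$ was found by Larsen and Lubotzky \cite{LL} for algebraic groups and by Liebeck and Shalev \cite{LS} for finite groups; see also \cite{GLM}. In type $A$, a bound $\exp(O(\sqrt{\log n}))$ for $R_n(\bH)$ appears in \cite{GLT} for $n$ below a middle binomial coefficient of $r+1$.

To prove Theorem \ref{thm:dimension}, we express $\dim L(\lambda)$ as the rank of a product of minors and degenerate this product. Rank arguments of this kind are common in algebraic complexity \cite{NW}, and antidiagonal initial terms of minors are familiar from \cite{KM}. For Theorem \ref{thm:growth}(c), we use the fact that the terms of Lusztig's character formula all have the same sign at a root of unity, an idea exploited in \cite{DNP}. Lusztig's formula is needed only for parts (b) and (c) of that theorem.

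Section \ref{sec:prelim} collects the results that we quote. The defining characteristic is treated in Section \ref{sec:defining} and the cross characteristic in Section \ref{sec:cross}. Theorems \ref{thm:quasisimple} and \ref{thm:main}, which use the classification of finite simple groups, are proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

The letters $C$ and $c$ stand for positive absolute constants, not always the same, and $n\ge 2$. We call a quantity \emph{small} if it is at most $\exp(C\sqrt{\log n\log q})$. Sums and products of boundedly many small quantities are small. So are $\log n$ and $\log q$, and so is $\min(q^{Cr},n^{C/r})$ for any $r\ge1$. We write $\tau(x)$ for the number of divisors of $x$. By Wigert's theorem \cite[Theorem 317]{HW},
\begin{equation}\label{eq:wigert}
\max_{x\le n}\tau(x)=2^{(1+o(1))\log n/\log\log n}.
\end{equation}

Define
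\[
\psi(x,y)=x\log(1+y/x)+y\log(1+x/y),\qquad \psi(0,y)=0.
\]
This function is increasing in both variables and homogeneous of degree one. For integers $x\ge0$ and $y\ge1$, we have the elementary estimates
\begin{gather}
\tfrac12\psi(x,y)\le\log\binom{x+y}{x}\le\psi(x,y)\le2\sqrt{xy},\label{eq:psi}\\
\log(1+x)\le\psi(x,1)\le3\log(1+x).\label{eq:psi1}
\end{gather}

\begin{lemma}\label{lem:tuples}
Suppose that each element of a set has a size $u\in\{0,1,2,\dots\}$, and that at most $\exp(A\sqrt u)$ elements have size $u$. Then there are at most $\exp((A+2)\sqrt{gU})$ tuples of $g$ elements with total size at most $U$.
\end{lemma}

\begin{proof}
By \eqref{eq:psi}, there are at most $\exp(2\sqrt{gU})$ choices for the sizes $u_1,\dots,u_g$. For each choice, $\sum\sqrt{u_i}\le\sqrt{gU}$.
\end{proof}

The lemma applies to partitions, with $A=\pi\sqrt{2/3}$.

Let $W$ be the Weyl group of $\bH$, and let $N=rh/2$ be the number of positive roots. A weight $\lambda$ is \emph{$p$-regular} if $p$ divides none of the numbers $\langle\lambda+\rho,\alpha^\vee\rangle$. We need two results on the defining characteristic.
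\begin{enumerate}
\item[(D1)] (Premet \cite{Pr}.) If $\bH$ is of classical type, $p>2$ and $\lambda$ is restricted, then $L(\lambda)$ and $V(\lambda)$ have the same set of weights.
\item[(D2)] (Lusztig's formula; see \cite{AJS} and \cite[II.8.22]{Ja}.) Suppose that $p$ exceeds a bound depending on the root system, and that $\lambda$ is dominant and $p$-regular with all $a_k<2p$. Then
\[
\ch L(\lambda)=\sum_y\det(y)\,P_y\,\ch V(y\cdot\lambda).
\]
Here $y$ runs over the elements of the affine Weyl group with $y\cdot\lambda$ dominant, the $P_y$ are non-negative integers, and $P_1=1$.
\end{enumerate}

Now let $H=\bH^F$ be quasisimple and defined over $\F_t$, with dual group $H^*=\bH^{*F}$, and let $\ell\ne p$ be a prime. For a semisimple $\ell'$-element $s\in H^*$, let $\cE_\ell(H,s)$ be the union of the Lusztig series $\cE(H,sy)$, where $y$ runs over the $\ell$-elements of $C_{H^*}(s)$. We use the basic properties of Lusztig series from \cite{GM}, together with the following facts.
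\begin{enumerate}
\item[(C1)] (Landazuri--Seitz \cite{LaS}.) Every non-trivial irreducible $\ell$-modular representation of $H$ has dimension at least $t^{cr}$.
\item[(C2)] (Brou\'e--Michel \cite{BM}.) Each $\cE_\ell(H,s)$ is a union of $\ell$-blocks. As observed in \cite{HM}, the degrees of its Brauer characters are therefore divisible by $|H^*:C_{H^*}(s)|_{p'}$.
\item[(C3)] Let $\tilde H$ be a finite reductive group with connected centre and with all simple components of classical type, and let $\mathbf{C}$ be the centraliser of $s$ in its dual. If $\ell$ is good, the number of irreducible Brauer characters in $\cE_\ell(\tilde H,s)$ is the number of unipotent characters of $\mathbf{C}^F$ \cite{GH}. If $\ell=2$, then $\mathbf{C}$ is a Levi subgroup, and the number is that of the unipotent classes of the finite Levi subgroup of $\tilde H$ dual to it (\cite{BR} and \cite{Ge}).
\end{enumerate}

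Finally, let $D^\lambda$ denote the irreducible modular representations of $\symm(d)$, where $d\ge5$.
\begin{enumerate}
\item[(S1)] (\cite[Theorem 5.1]{GLT}.) Up to tensoring with the sign, every irreducible module is some $D^\lambda$ with $\dim D^\lambda\ge2^{(d-\lambda_1)/2}$.
\item[(S2)] (Kleshchev \cite[Chapter 11]{Kl}.) If $\lambda_1>\lambda_2+1$, then $D^{(\lambda_1-1,\lambda_2,\dots)}$ is a composition factor of the restriction of $D^\lambda$ to $\symm(d-1)$.
\item[(S3)] (Wagner \cite{Wa}.) A faithful irreducible representation of the double cover of $\alt(d)$ has dimension at least $2^{cd}$.
\end{enumerate}

\section{Defining characteristic}\label{sec:defining}

In this section we prove Theorem \ref{thm:dimension}, Corollary \ref{cor:weyl} and the statements about $R_n(\bH)$ in Theorem \ref{thm:growth}. The ground field $\K$ is algebraically closed of characteristic $p$.

Consider a polynomial $f$ over $\K$ whose variables are divided into \emph{left} and \emph{right} variables. Its \emph{rank} is the rank of its coefficient matrix, with rows indexed by left monomials and columns by right monomials. The rank has three properties.
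\begin{enumerate}
\item[(R1)] It does not increase if we substitute polynomials in left variables for the left variables, and likewise on the right.
\item[(R2)] It is multiplicative on polynomials with no variable in common.
\item[(R3)] Give the variables integer weights. Then the \emph{initial form} of $f$, the sum of its terms of least weight, has rank at most that of $f$.
\end{enumerate}
To see (R3), multiply each variable of weight $w$ by $T^w$. This rescales the rows and columns and so preserves the rank over $\K(T)$. Now divide by the lowest power of $T$ and put $T=0$.

We begin with $\GL_m$. Let $\Delta_k$ be the top left $k\times k$ minor. For a dominant weight $\lambda=\sum_{k<m}a_k\omega_k$, not necessarily restricted, put $f_\lambda=\prod_k\Delta_k^{a_k}$.

\begin{lemma}\label{lem:rank}
Let $g$ and $h$ be $m\times m$ matrices of left and right variables, respectively. Then $f_\lambda(gh)$ has rank $\dim L(\lambda)$.
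\end{lemma}

\begin{proof}
Let $v$ be a highest weight vector of $L(\lambda)$, and let $v^*$ be the linear form that is $1$ on $v$ and vanishes on the other weight spaces. The functions $f_\lambda(g)$ and $v^*(gv)$ agree on diagonal matrices. Both are invariant under lower unitriangular matrices on the left and upper unitriangular matrices on the right. So they agree on a dense set, and hence everywhere. For dual bases $(b_i)$ and $(b_i^*)$, we obtain
\[
f_\lambda(gh)=\sum_i v^*(gb_i)\,b_i^*(hv).
\]
Since $L(\lambda)$ is irreducible, the left factors are linearly independent, and so are the right factors.
\end{proof}

For $K\le m$, let $\lambda^{[K]}$ be the weight of $\GL_{m-K}$ with coefficients $a_{K+1},\dots,a_{m-1}$. If $m-K\le1$, we take $L(\lambda^{[K]})$ to be trivial. Block diagonal matrices $g$ and $h$ show that $\dim L(\lambda)\ge\dim L(\lambda^{[K]})$. The key step is the following improvement.

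\begin{prop}\label{prop:block}
Let $2\le2u\le m$ and $B=\lfloor(m-1)/(2u-1)\rfloor$. Then
\[
\dim L(\lambda)\ge\dim L(\lambda^{[2u]})\prod_{k<2u,\ a_k<p}\binom{a_k+B}{B}^{\min(k,2u-k)}.
\]
\end{prop}

\begin{proof}
Use blocks of sizes $u$, $u$ and $m-2u$, and put
\[
g=\begin{pmatrix}I&x&y\\0&I&0\\0&0&g'\end{pmatrix},\quad
h=\begin{pmatrix}x'&I&0\\I&0&0\\z&0&h'\end{pmatrix},\quad
gh=\begin{pmatrix}X&I&yh'\\I&0&0\\g'z&0&g'h'\end{pmatrix},
\]
where $X=x+x'+yz$. The entries of $x,y,g'$ are left variables, and those of $x',z,h'$ are right variables.

Expand the minors of $gh$ along the rows and columns of the middle block. Up to sign, $\Delta_k(gh)$ is
\begin{itemize}
\item the top left minor of $X$ of size $k$, if $k\le u$;
\item the bottom right minor of $X$ of size $2u-k$, if $u\le k\le2u$;
\item the minor $\Delta_{k-2u}(g'h')$, if $k\ge2u$.
\end{itemize}
For $k<2u$, call this minor $\delta_k$. Its antidiagonal consists of the $\min(k,2u-k)$ positions $(i,j)$ of $X$ with $i+j=k+1$. By Lemma \ref{lem:rank}, (R1) and (R2), it is enough to bound the rank of $f=\prod_{k<2u}\delta_k^{a_k}$ from below.

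We have $(2u-1)(B-1)\le m-2u$. So we may label some of the columns of $y$, and the corresponding rows of $z$, by the pairs $(s,b)$ with $|s|<u$ and $1\le b<B$. Set the other columns and rows equal to zero. Assign weights as follows:
\[
x_{ij},\,x'_{ij}:\ 2(i+j)^2,\qquad y_{i,(s,b)}:\ (2i-s)^2,\qquad z_{(s,b),j}:\ (2j+s)^2 .
\]
Since $(2i-s)^2+(2j+s)^2=2(i+j)^2+2(s-i+j)^2$, the initial form of $X_{ij}$ has weight $2(i+j)^2$ and equals
\[
\xi_{ij}=x_{ij}+x'_{ij}+\sum_{b=1}^{B-1}y_{i,(i-j,b)}\,z_{(i-j,b),j}.
\]
No variable occurs in two different $\xi_{ij}$.

Among the permutations $\pi$ of an interval, the sum $\sum_i(i+\pi(i))^2$ is least for the order-reversing one and for no other. Thus the initial form of $\delta_k$ is its antidiagonal term. The initial form of $f$ is therefore
\[
\pm\prod_{i,j\le u}\xi_{ij}^{\,a_{i+j-1}}.
\]
Now $\xi_{ij}$ has $B+1$ terms. If $a<p$, all $\binom{a+B}{B}$ multinomial coefficients of $\xi_{ij}^a$ are non-zero in $\K$. In each of the resulting monomials, the left part determines the right part and conversely. So $\xi_{ij}^a$ has rank $\binom{a+B}{B}$. If $a\ge p$, its rank is at least $1$. The result follows from (R2) and (R3).
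\end{proof}

\begin{lemma}\label{lem:typeA}
For every dominant weight $\lambda$ of $\GL_m$,
\[
\sum_{k:\ a_k<p}\psi\bigl(\min(k,m-k)\,a_k,\ m\bigr)\le320\log\dim L(\lambda).
\]
\end{lemma}

\begin{proof}
We first give four lower bounds for $\dim L(\lambda)$. Each $k\le m/2$ with $a_k<p$ will contribute to one of them a factor at least $\binom{a_k+B}{B}^{k/4}$, for some integer $B\ge m/(5k)$.

For $m/4<k\le m/2$, this is achieved by Proposition \ref{prop:block} with $u=\lfloor m/2\rfloor$.

For $k\le m/4$, let $u=2^j$ be such that $u\le k<2u$, and put $K=\lfloor u/2\rfloor$. Apply the proposition to $\lambda^{[K]}$ with this $u$. Then
\[
B\ge\Bigl\lfloor\frac{m-K}{2u}\Bigr\rfloor\ge\frac{m}{5u}\ge\frac m{5k},
\]
and the exponent belonging to $a_k$ is $\min(k-K,2u+K-k)\ge u/2\ge k/4$. The factor left over is $\dim L(\lambda^{[K+2u]})$, and $K+2u\le4u$. Hence we may continue with $j+3$ in place of $j$. This gives one lower bound for each class of $j$ modulo $3$.

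By \eqref{eq:psi} and the homogeneity of $\psi$,
\[
\frac k4\log\binom{a_k+B}{B}\ge\frac18\psi(ka_k,kB)\ge\frac1{40}\psi(ka_k,m).
\]
So the terms with $k\le m/2$ add up to at most $160\log\dim L(\lambda)$. Passing to the dual module gives the same for $k\ge m/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
By \eqref{eq:psi}, it suffices to prove that
\begin{equation}\label{eq:energy}
\sum_{k=1}^r\psi(k^*a_k,r)\le C\log\dim L(\lambda).
\end{equation}
Restriction to a simple root subgroup $\SL_2$ gives $\dim L(\lambda)\ge a_k+1$. By \eqref{eq:psi1}, this proves \eqref{eq:energy} for $r<16$. Type $A$ is covered by Lemma \ref{lem:typeA}. There remain the types $B_r$, $C_r$ and $D_r$ with $r\ge16$.

Write $\lambda=(\lambda_1,\dots,\lambda_r)$ in the standard coordinates, so that $a_k=\lambda_k-\lambda_{k+1}$ for $k<r$. Let $\mathbf{L}$ be the Levi subgroup of type $A_{r-1}$. If $\mu\in W\lambda$ is dominant for $\mathbf{L}$, then a vector of weight $\mu$ is a maximal vector for $\mathbf{L}$. Hence $\dim L(\lambda)$ is at least the dimension of the irreducible $\mathbf{L}$-module of highest weight $\mu$, and Lemma \ref{lem:typeA} applies to that module.

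The choice $\mu=\lambda$ bounds the terms of \eqref{eq:energy} with $k\le r/2$. Next take an even integer $j$ with $r/8\le j\le r/4$, and put
\[
\mu=(\lambda_{j+1},\dots,\lambda_r,-\lambda_j,\dots,-\lambda_1).
\]
For $r/2<k<r$, the number $a_k$ is the coefficient of $\mu$ at the node $k-j$, and $\min(k-j,r-k+j)\ge k/8$. This bounds the terms with $r/2<k<r$.

In type $D$, the term $k=r$ is bounded by applying the graph automorphism. In types $B$ and $C$, it suffices by \eqref{eq:psi1} to show that $\dim L(\lambda)\ge(a_r+1)^r$. If $p>2$, the set of weights is saturated by (D1). Moving along the roots proportional to the coordinate vectors, we can vary each coordinate independently through at least $a_r+1$ values. If $p=2$ and $a_r=1$, all coordinates of $\lambda$ are non-zero, and sign changes give $2^r$ weights.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
We have $\dim V(\lambda)\le\prod_k(\dim V(\omega_k))^{a_k}$. In the classical types, $\dim V(\omega_k)\le\binom{2r+1}{k^*}$. So $\log\dim V(\omega_k)\le C\psi(k^*,r)$ in all types.

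The function $1/(1+e^v)$ is log-concave. Hence so is its tail integral $\log(1+e^{-v})$, and so is
\[
\psi(e^z,1)=\int_{-\infty}^z e^v\log(1+e^{-v})\,dv.
\]
For $a\ge1$, the ratio $\psi(ax,1)/\psi(x,1)$ therefore decreases in $x$. Comparing $x=k^*/r$ with $x=1$, we get $\psi(k^*a,r)\ge\frac12\log(1+a)\,\psi(k^*,r)$. Since $a_k<p$, it follows that
\[
\log\dim V(\lambda)\le C\,\frac p{\log p}\sum_k\psi(k^*a_k,r).
\]
Now apply \eqref{eq:energy}.

For sharpness, take $\bH=\SL_{2k}$ with $k\ge p$, and $\lambda=(p-1)\omega_k$. Then $L(\lambda)$ is a composition factor of $\K[x_1,\dots,x_{2k}]/(x_1^p,\dots,x_{2k}^p)$, so $\dim L(\lambda)\le p^{2k}$. Weyl's formula gives $\dim V(\lambda)\ge(1+\frac{p-1}{2k})^{k^2}\ge e^{k(p-1)/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(a) for $R_n(\bH)$]
Let $s\ge2/r$. By \eqref{eq:energy} and the inequality $\psi(x,r)\ge r\log(1+x/r)$,
\[
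R_n(\bH)\le n^{Cs}\prod_{k=1}^r\ \sum_{a\ge0}(1+k^*a/r)^{-sr}.
\]
Estimate the terms with $a\ge2$ by an integral, and use $(1+k^*/r)^r\ge2^{k^*}$. This shows that the inner sum is at most $1+2^{-sk^*}(1+4/(sk^*))$. Each value of $k^*$ occurs at most twice, so the logarithm of the product is at most
\[
\frac2s\int_0^\infty\log\bigl(1+2^{-x}(1+4/x)\bigr)\,dx=\frac Cs.
\]
Take $s=2/r+1/\sqrt{\log n}$.
\end{proof}

Since also $R_n(\bH)\le p^r$, we obtain a bound independent of the rank:
\begin{equation}\label{eq:rankfree}
R_n(\bH)\le\exp\bigl(C\sqrt{\log n\log p}\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:growth}(c)]
In this proof, implied constants depend on the root system. If all $a_k<b$, then $\dim V(\lambda)\le b^N$. As $r/N=2/h$, this gives the lower bound. For the upper bound, we must show that $R_n(\bH)=O(n^{2/h})$, and we may assume that $p$ is large.

If $\lambda$ is restricted, then $\lambda+j\rho$ is $p$-regular for some $0\le j\le N$, because each positive root excludes at most one $j$. Moreover, $\dim L(\lambda+j\rho)\le\dim L(\lambda)\dim L(j\rho)$. So it suffices to count the weights $\lambda$ that satisfy the hypotheses of (D2) and have $\dim L(\lambda)=O(n)$.

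Specialise characters by $e^\mu\mapsto\exp(2\pi i\langle\mu,\rho^\vee\rangle/p)$. By Weyl's formulas, $\ch V(\lambda)$ becomes
\[
Q(\lambda)=\prod_{\alpha>0}\frac{\sin(\pi\langle\lambda+\rho,\alpha^\vee\rangle/p)}{\sin(\pi\langle\rho,\alpha^\vee\rangle/p)},
\]
and $Q(y\cdot\lambda)=\det(y)Q(\lambda)$. By (D2), $\ch L(\lambda)$ becomes $Q(\lambda)\sum_yP_y$. Hence $\dim L(\lambda)\ge|Q(\lambda)|$. Writing $\|x\|$ for the distance from $x$ to $p\mathbb{Z}$, we deduce that
\[
P(\lambda):=\prod_{\alpha>0}\|\langle\lambda+\rho,\alpha^\vee\rangle\|=O(n).
\]
The function $P$ is invariant under the affine Weyl group, and our weights lie in boundedly many alcoves. We may therefore count in the fundamental alcove.

Let $x_0,\dots,x_r$ be the simple affine coroots evaluated at $\lambda+\rho$. They are positive integers, and any $r$ of them determine $\lambda$. Arrange them as $y_1\le\dots\le y_{r+1}$, and fix one of the possible orderings. For $\alpha>0$, both $\langle\lambda+\rho,\alpha^\vee\rangle$ and $p-\langle\lambda+\rho,\alpha^\vee\rangle$ are non-negative integral combinations of the $x_i$. Thus the factor of $P(\lambda)$ belonging to $\alpha$ is at least $y_1$. It is at least $y_{k+1}$ unless $\alpha^\vee$ lies in the span of the linear parts of $y_1,\dots,y_k$.

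For $k<r$, the coroots in this span form a proper parabolic subsystem of rank $k$. Its components have Coxeter numbers less than $h$, so it has at most $k(h-1)/2$ positive elements. Consequently
\[
P(\lambda)\ge y_1^N\prod_{k=1}^{r-1}\Bigl(\frac{y_{k+1}}{y_k}\Bigr)^{(r-k)h/2+1/2}=(y_1\cdots y_r)^{h/2}\,(y_r/y_1)^{1/2}.
\]
Divide the tuples into boxes $2^{b_k}\le y_k<2^{b_k+1}$, and put $j=b_r-b_1$. A box that contains a solution has $2^{b_1+\dots+b_r}=O(n^{2/h}2^{-j/h})$ points. For fixed differences $b_k-b_1$, these sizes form a geometric progression in $b_1$. For given $j$, there are at most $(j+1)^r$ choices of differences. As $\sum_j(j+1)^r2^{-j/h}$ converges, the total is $O(n^{2/h})$.
\end{proof}

The last lemma of this section will let us sum over all ranks. In a classical type, put $|\lambda|=\sum k^*a_k$. If $|\lambda|<r/4$, then $\lambda$ is described by two partitions of total size $|\lambda|$, which we call its \emph{label}. In type $A$, the label is $(\mu,\nu)$ when $\lambda=(\mu_1,\mu_2,\dots,0,\dots,0,\dots,-\nu_2,-\nu_1)$. In the other types, $\lambda=(\mu_1,\mu_2,\dots,0)$ and $\nu$ is empty.

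\begin{lemma}\label{lem:stable}
There is an absolute constant $C_1$ with the following property. If $\bH$ is classical, $\lambda$ is restricted, $\dim L(\lambda)\le n$ and $r>C_1\log n$, then $|\lambda|\le C\log\dim L(\lambda)<r/4$. For a fixed type and a fixed non-empty label, $\dim L(\lambda)$ is strictly increasing in $r$, in the range $r>4|\lambda|$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:energy}, since $\psi(x,r)\ge\min(x,r)\log2$.

For the second, delete one of the zero coordinates of $\lambda$. Under the subgroup of rank $r-1$ belonging to the other coordinates, the highest weight vector generates a submodule. This has as a quotient the irreducible module with the same label. All weights of the submodule vanish at the deleted coordinate, but some $W$-conjugate of $\lambda$ does not. So the submodule is proper.
\end{proof}

\section{Cross characteristic}\label{sec:cross}

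Let $H=\bH^F$ be quasisimple of rank $r$ over $\F_t$, and let $\ell\ne p$ be a prime. We bound the number of representations of $H$, and then the number of groups $H$ that can occur in a given dimension. Write $l(s)$ for the number of irreducible Brauer characters in $\cE_\ell(H,s)$.

\begin{lemma}\label{lem:series}
We have $l(s)\le e^{Cr}$. If $r>8$ and $C^\circ_{\bH^*}(s)$ has at most $b$ simple factors, then $l(s)\le(r+1)\exp(C\sqrt{br})$.
\end{lemma}

\begin{proof}
Choose a regular embedding of $\bH$ into a group $\tilde\bH$ with connected centre, and lift $s$ to an $\ell'$-element of the dual of $\tilde H$, again called $s$. Each irreducible Brauer character in $\cE_\ell(H,s)$ lies under one in $\cE_\ell(\tilde H,s)$, and the latter has at most $r+1$ distinct constituents on $H$. So we may count in $\tilde H$.

Suppose that $r>8$. A simple classical group of rank $a$ has at most $\exp(C\sqrt a)$ unipotent characters, and in odd characteristic at most that many unipotent classes. Both claims now follow from (C3) and the Cauchy--Schwarz inequality.

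Suppose that $r\le8$. We adapt the argument of \cite{GH} to bound the dimension of the space spanned by the restrictions of $\cE_\ell(\tilde H,s)$ to the $\ell$-regular elements. For an $\ell$-element $y$ centralising $s$, put $\mathbf{C}=C(sy)$ and $\mathbf{S}=Z(\mathbf{C})^\circ$. Let $L$ be dual to the Levi subgroup $C(\mathbf{S})$. Up to sign, Lusztig induction is a bijection from $\cE(L,sy)$ to $\cE(\tilde H,sy)$.

Let $z\in\mathbf{S}^F$ be an $\ell$-element with $C(syz)=\mathbf{C}$. Then $\cE(L,syz)$ is obtained from $\cE(L,sy)$ by multiplying with a linear character of $\ell$-power order. Lusztig induction commutes with restriction to $\ell$-regular elements. So $\cE(\tilde H,syz)$ and $\cE(\tilde H,sy)$ have the same restrictions.

It remains to note that three quantities are bounded: the number of subgroups $\mathbf{C}$ up to conjugacy in $C(s)^F$, the index $|Z(\mathbf{C}):\mathbf{S}|$, and the size of a Lusztig series.
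\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(a) for $R_n(H,\ell)$]
By (C1), we may assume that $t^r\le n^C$. If $r\le8$, then $R_n(H,\ell)\le|H|\le n^C$. So let $r>8$, and suppose that $\cE_\ell(H,s)$ contains a Brauer character of degree at most $n$.

Lift $s$ to an $F$-fixed element of the general linear or conformal group belonging to $\bH^*$. Let $m>r$ be the dimension of the natural module, and let $m-j$ be the largest multiplicity of an eigenvalue. At least $mj$ ordered pairs of standard basis vectors have different eigenvalues. All but at most $m$ of these pairs give roots that are non-trivial on $s$, and each root arises at most twice. If $C^\circ_{\bH^*}(s)$ has $N_s$ positive roots, it follows that $N-N_s\ge m(j-1)/4$. By (C2) and the order formula for finite reductive groups,
\[
n\ge|H^*:C_{H^*}(s)|_{p'}\ge4^{-r}(r+1)^{-1}t^{N-N_s}.
\]
Together with $t^r\le n^C$, this gives
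\begin{equation}\label{eq:support}
t^{(j+1)r}\le n^C.
\end{equation}

The characteristic polynomial of the lift has coefficients in $\F_{t^2}$. If $j<m/2$, the eigenvalue of multiplicity $m-j$ lies in $\F_{t^2}$ as well. In either case, there are at most $t^{4j+2}$ possible polynomials. Together with the multiplier, the polynomial determines the geometric class up to two choices, and a geometric class contains at most $r+1$ classes of $H^*$. By \eqref{eq:support}, there are thus at most $(r+1)n^{C/r}$ classes of elements $s$.

Finally, $C^\circ_{\bH^*}(s)$ has at most $2(j+1)$ simple factors. So Lemma \ref{lem:series} and \eqref{eq:support} give $l(s)\le\exp(C\sqrt{\log n})$. Since $r\le C\log n$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(b)]
By (a), we may assume that $r$ is bounded in terms of $\epsilon$. For $R_n(\bH)$, we then use (c).

For $R_n(H,\ell)$, note that $\cE(H,s)$ contains a character of degree $|H^*:C_{H^*}(s)|_{p'}$. By (C2) and Lemma \ref{lem:series}, $R_n(H,\ell)$ is therefore at most $e^{Cr}$ times the number of complex irreducible characters of degree at most $n$. By \cite[Theorem 1.1]{LS}, the sum of $\chi(1)^{-2/h-\epsilon}$ over the complex irreducible characters is bounded independently of $t$. This proves the claim.
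\end{proof}

\begin{lemma}\label{lem:field}
Let $q$ be a power of $\ell$. The number of absolutely irreducible representations of $H$ over $\F_q$ of dimension at most $n$ is small.
\end{lemma}

\begin{proof}
Consider the Galois automorphism that raises roots of unity of $\ell'$-order to the $q$th power and fixes those of $\ell$-power order. It fixes every Brauer character afforded over $\F_q$, and it maps $\cE_\ell(H,s)$ to $\cE_\ell(H,s^q)$. So only those $s$ occur that are conjugate to $s^q$ in $\bH^*$.

The number of such geometric classes is the average, over $w\in W$, of the number of solutions of $s^q=w(s)$ in a maximal torus. Each of these numbers is at most $|\det(q-w)|\le(q+1)^r$. By Lemma \ref{lem:series}, $H$ has at most $q^{Cr}$ absolutely irreducible representations over $\F_q$. Combine this with Theorem \ref{thm:growth}(a).
\end{proof}

\begin{lemma}\label{lem:groups}
At most $2^{(1+o(1))\log n/\log\log n}$ groups $H$ have an irreducible cross-characteristic representation of dimension exactly $n$.
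\end{lemma}

\begin{proof}
By (C1), $r\le C\log n$ and $t\le n^{C/r}$. This suffices for $r\ge(\log\log n)^2$. It also shows that there are only $O(\log n)$ Suzuki and Ree groups to consider. For the other groups, we claim that
\begin{equation}\label{eq:divides}
t-1\ \text{ divides }\ (2h)!\,(n-j)\quad\text{for some $j$ with }0\le j\le|W|,\ j<n.
\end{equation}

Let $M$ be the module, let $B=TU$ be a Borel subgroup of $H$, and put $j=\dim M^U$. Then $j<n$. If $j>0$, then $M$ is a quotient of a module induced from a one-dimensional module of $B$. Taking $U$-fixed points is exact, so $j\le|U\backslash H/B|\le|W|$.

The sum of the positive coroots gives a homomorphism $\F_t^\times\to T$. Through it, $a\in\F_t^\times$ acts on the root subgroup of a root of height $i$ as multiplication by $a^{2i}$. Suppose that $a$ fixes a non-trivial irreducible character of $U$. By Brauer's permutation lemma, it fixes a non-trivial class of $U$. As the action is coprime, it then fixes a non-trivial element. Hence $a^{2i}=1$ for some $1\le i<h$.

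So the stabiliser in $\F_t^\times$ of a non-trivial irreducible character of $U$ has order dividing $(2h)!$. The non-trivial isotypic components of $M|_U$ have total dimension $n-j$ and are permuted by $\F_t^\times$. This proves \eqref{eq:divides}.

For each Lie type there are thus at most $(|W|+1)(2h)!\max_{x\le n}\tau(x)$ values of $t$. When $r<(\log\log n)^2$, we have $(|W|+1)(2h)!\le\exp(O((\log\log n)^3))$. Now apply \eqref{eq:wigert}.
\end{proof}

\section{Main result}\label{sec:main}

We first count representations of the alternating groups. Here, as in Lemmata \ref{lem:stable} and \ref{lem:groups}, it matters that the dimension is exactly $n$.

\begin{lemma}\label{lem:alt}
In any fixed characteristic, the covering groups of all the simple groups $\alt(d)$ together have at most $\exp(C\sqrt{\log n})$ irreducible representations of dimension $n$.
\end{lemma}

\begin{proof}
We may assume that $d\ge8$. For faithful representations of the double cover, (S3) gives $d\le C\log n$, and each of these groups has at most $\exp(C\sqrt d)$ conjugacy classes.

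An irreducible representation of $\alt(d)$ of dimension $n$ is one of at most two constituents of some $D^\lambda$ of dimension $n$ or $2n$. By (S1), we may take $\lambda=(d-|\mu|,\mu)$ with $|\mu|\le C\log n$. There are at most $\exp(C\sqrt{\log n})$ such $\mu$.

Fix $\mu$. By (S2), $\dim D^\lambda$ is non-decreasing in $d$ for $d>2|\mu|$. If it takes the same value at $d$ and $d+2$, the module for $\symm(d+2)$ is irreducible on $\symm(d)$. The transposition $(d+1,d+2)$ then acts as a scalar, so the module has dimension $1$. Hence each $\mu$ allows at most $2|\mu|+4$ values of $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quasisimple}]
Each subgroup in question is the image of an absolutely irreducible representation over $\F_q$ of the universal cover of a simple group. Equivalent representations have conjugate images. So it is enough to count representations, and we do this family by family.

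\medskip

\textbf{Sporadic groups and exceptional covers.} The sporadic groups, and the groups of Lie type whose universal cover is not of the form $\bH^F$, are finite in number. They contribute a bounded amount.

\medskip

\textbf{Alternating groups.} Their contribution is small by Lemma \ref{lem:alt}.

\medskip

\textbf{Cross characteristic.} By Lemmata \ref{lem:field} and \ref{lem:groups}, the contribution is at most $2^{(1+o(1))\log n/\log\log n}$ times a small quantity.

\medskip

\textbf{Defining characteristic.} Let $q=p^f$, and let $H=\bH^F$ be defined over $\F_{p^e}$. By Steinberg's theorems \cite{St}, each irreducible module has a unique expression
\[
M=\bigotimes_{i=0}^{e-1}L(\lambda_i)^{(i)},
\]
where $(i)$ denotes the $i$th Frobenius twist and the $\lambda_i$ are restricted. For Suzuki and Ree groups, the $\lambda_i$ are required in addition to be supported on the short simple roots.

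On $H$ we have $L(\lambda)^{(e)}\cong L(\gamma\lambda)$ for a diagram symmetry $\gamma$, possibly trivial. Extend the sequence to all $i\in\mathbb{Z}$ by the rule $\gamma\lambda_{i+e}=\lambda_i$. If $M$ is defined over $\F_q$, then $M^{(f)}\cong M$, and so $\lambda_{i+f}=\lambda_i$ for all $i$. Put $g=\gcd(e,f)$. Then $M$ is determined by $H$ and $(\lambda_0,\dots,\lambda_{g-1})$, and
\begin{equation}\label{eq:tensor}
n=\Bigl(\prod_{i<g}\dim L(\lambda_i)\Bigr)^{e/g}.
\end{equation}
In particular $e\le f\log_2n$, so the number of choices for $e$ is small. Fix $e$.

Suppose first that $H$ is exceptional or that $r\le C_1\log n$. There are $O(\log n)$ such groups. Give a restricted weight the size $\lceil\log_2\dim L(\lambda)\rceil$. By \eqref{eq:tensor}, our tuples have total size at most $2\log_2n$. By \eqref{eq:rankfree}, Lemma \ref{lem:tuples} applies with $A=C\sqrt{\log p}$. As $g\log p\le\log q$, the number of tuples is small.

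Suppose next that $H$ is classical and $r>C_1\log n$. By Lemma \ref{lem:stable} and \eqref{eq:tensor}, the labels of the $\lambda_i$ form a tuple of $2g$ partitions of total size at most $C\log n$. The number of such tuples is small by Lemma \ref{lem:tuples}. For each tuple and each classical family, the right hand side of \eqref{eq:tensor} is strictly increasing in $r$. So at most one rank gives the dimension $n$.

\medskip

\textbf{Conclusion.} The four contributions add up to the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $n\ge13$. Let $V$ be the natural module, defined over $\F_q$ or $\F_{q^2}$, and let $\mathrm{P}\Delta$ be its projective similarity group. The index $\sigma=|\mathrm{P}\Delta:G_0|$ is at most $\min(n,q+1)$ in the linear and unitary cases, and at most $8$ otherwise \cite[Table 2.1.D]{KL}. So $\sigma$ is small. Each $\mathrm{P}\Delta$-class of subgroups of $G_0$ splits into at most $\sigma$ classes under $G_0$.

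Let $M$ be an irreducible maximal subgroup of $G$. By Aschbacher's theorem, in the form given in \cite{KL}, it belongs to one of the families $\mathcal{C}_2,\dots,\mathcal{C}_8$ or to $\mathcal{S}$.

In the first case, $M=N_G(M\cap G_0)$. By \cite[Tables 3.5.A--F]{KL}, the subgroups $M\cap G_0$ fall into $O(\tau(n)+\log n+\log q)$ classes under $\mathrm{P}\Delta$. By \eqref{eq:wigert}, these contribute no more than the stated bound.

In the second case, $M$ is the normaliser of its socle, and the socle is the image of an absolutely irreducible quasisimple subgroup of $\GL(V)$. If two such subgroups are conjugate in $\GL(V)$, their images are conjugate under $\mathrm{P}\Delta$ \cite[Corollary 2.10.4]{KL}. Apply Theorem \ref{thm:quasisimple} over $\F_q$ or $\F_{q^2}$, and multiply by $\sigma$.
\end{proof}

It remains to justify the claims of sharpness made in the introduction. Let $G=\PSL_n(q)$ with $n\ge13$. We read maximality and class numbers from \cite[Table 3.5.A]{KL}.

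For each divisor $a$ of $n$ with $3\le a<n$, the stabiliser of a decomposition of $V$ into subspaces of dimension $a$ is maximal. So $m^*(G)\ge\tau(n)-3$. Together with Theorem \ref{thm:main} and \eqref{eq:wigert}, this proves \eqref{eq:limsup}.

Next let $q\ge4$ and $n=(q-1)^j$, with $j\ge3$ fixed. The stabilisers of tensor decompositions with a factor of dimension $q-1$ are maximal and form $q-1$ classes. So $m^*(G)\ge n^{1/j}$, although $q$ is only $n^{1/j}+1$.

\begin{remark}
The factor $\exp(C\sqrt{\log n\log q})$ in Theorem \ref{thm:quasisimple} has the right shape. Fix $r$, and let $q=2^f$ with $f$ a large multiple of $2^r$. Consider the modules $\bigotimes_{i<f}L(\lambda_i)^{(i)}$ of $\SL_{r+1}(q)$ in which each of the $2^r$ restricted weights occurs equally often. They all have the same dimension $n\le q^{r(r+1)/2}$, and they give $q^{r-o(1)}$ classes of subgroups. This is at least $\exp((1-o(1))\sqrt{\log n\log q})$.
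\end{remark}

\end{document}
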